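\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}

\begin{document}
\title{Soliton Resolution for the $b$-family of Peakon Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long-time behavior of the $b$-family of peakon equations when the momentum is an arbitrary finite nonnegative measure. For every $b>1$ we prove that the solution splits into a train of peakons and a remainder. The remainder tends to zero in $H^1$ on every half-line $x>\eps t$, and on the whole line in time average. Neither smallness nor integrability is used. As a consequence, peakons are asymptotically stable for all $b>1$, whereas they are nonlinearly unstable for all $b\le1$. If the momentum to the right of $x$ is $O(x^{-p})$ with $p>\max(1,b-2)$, the peakons have distinct speeds, follow straight lines asymptotically, and are infinite in number unless the solution is a finite multipeakon. This condition on $p$ is sharp for every non-integrable $b>1$.
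\end{abstract}

\section{Introduction}

The equations
\begin{equation}\label{bfam}
u_t-u_{xxt}+(b+1)uu_x=bu_xu_{xx}+uu_{xxx},\qquad b\in\R,
\end{equation}
are known as the $b$-family. Its only integrable members are the Camassa--Holm equation ($b=2$, \cite{CH}) and the Degasperis--Procesi equation ($b=3$, \cite{DP,DHH}). With $\phi(x)=e^{-|x|}$, the weak form of Eq.~\eqref{bfam} is
\begin{equation}\label{weak}
u_t+\frac12\Big(u^2+\phi*\Big[\frac b2u^2+\frac{3-b}2u_x^2\Big]\Big)_x=0 .
\end{equation}
For every $b$ it is solved by the peakons $c\phi(x-ct)$, and by multipeakons, which are finite sums of peakons with varying heights and positions.

The simulations of Holm and Staley \cite{HS1,HS2} show three kinds of long-time behavior:
\begin{itemize}
\item for $b>1$, an initial pulse breaks up into peakons;
\item for $-1<b<1$, it spreads into a ramp that ends in a cliff;
\item for $b<-1$, it settles into stationary waves called leftons.
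\end{itemize}
The first observation is a case of the soliton resolution conjecture, and it is the subject of this article.

Charalampidis, Parker, Kevrekidis and Lafortune \cite[Theorem 2.1]{CPKL} detected the threshold $b=1$ at the linear level. For $b<1$, the linearization about a peakon has eigenvalues filling $0<|\operatorname{Re}\lambda|\le c(1-b)$, with eigenfunctions that lie in $H^s$ for all $s<3/2$ up to the translation mode. The answer depends on the function space: in $L^2$ the peakon is spectrally unstable for every $b$ \cite{LP}.

At the nonlinear level, orbital stability was proved for $b=2$ in \cite{CS} and for $b=3$ in \cite{LL}. Chen and Qiao \cite{CQ} have recently proved it for all $b>1$, for data with nonnegative momentum. Convergence to peakons has been established in the integrable cases. Molinet \cite{M1,M2} proved asymptotic stability for $b=2,3$, together with a rigidity theorem for localized solutions when $b\ge1$. For $b=2$, Eckhardt and Teschl \cite{ET} used inverse spectral theory to show that large data split into peakons. For $b=3$, finite multipeakons are described explicitly in \cite{LS}.

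Our goal is to prove the splitting into peakons for all $b>1$ and for data of any size. The results are stated in Section~\ref{s:main}. In Section~\ref{s:extract} we extract the peakons one at a time, starting from the right. Section~\ref{s:traj} determines their trajectories for decaying data. In Section~\ref{s:coll} we use collisions of two and three peakons to show that the hypotheses on $b$ and on the decay are sharp. Section~\ref{s:concl} lists what remains open.

\section{Main Results}\label{s:main}

We consider data $u_0=\phi*\mu_0$, where $\mu_0=\frac12(u_0-u_0'')$ is a nonnegative measure of total mass $M\in(0,\infty)$. For every $b$, Eq.~\eqref{weak} has a unique solution $u\in C([0,\infty);H^1)$ of the form $u(t)=\phi*\mu_t$ with $\mu_t\ge0$ of bounded mass, and this mass equals $M$. If a sequence of such data converges in $W^{1,1}$, then for each $t$ the measures $\mu_t$ converge against bounded continuous functions. See \cite{EY} and \cite[Proposition 2.2]{M2}.

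\begin{theorem}\label{t:res}
Let $b>1$. There are $n\in\{0,1,\dots,\infty\}$, positive numbers $c_1\ge c_2\ge\cdots$ with $\sum_{j=1}^nc_j\le M$, and $C^1$ curves $x_j$ with $x_j'(t)\to c_j$ and $x_j(t)-x_{j+1}(t)\to\infty$, such that the remainder
\[
w(t)=u(t)-\sum_{j=1}^nc_j\phi(\cdot-x_j(t))
\]
satisfies
\begin{gather}
\lim_{t\to\infty}\|w(t)\|_{H^1(\eps t,\infty)}=0\quad\text{for every }\eps>0,\label{res1}\\
\lim_{T\to\infty}\frac1T\int_0^T\|w(t)\|_{H^1(\R)}^2\,dt=0.\label{res2}
\end{gather}
If $\mu_0((x,\infty))=o(1/x)$ as $x\to+\infty$, then $n\ge1$. If $\sum c_j=M$, then $w(t)\to0$ in $H^1(\R)$, and this is always the case for $b=2$ and $b=3$.
\end{theorem}

Eq.~\eqref{res1} determines $n$ and the $c_j$, and it determines each $x_j$ up to $o(1)$. Combining the theorem with \cite{CQ} and with an elementary two-peakon computation gives the nonlinear form of the threshold in \cite{CPKL}, including the value $b=1$.

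\begin{corollary}\label{c:stab}
Let $c>0$.
\begin{itemize}
\item[(a)] Let $b>1$ and $\eps>0$. If $u_0=\phi*\mu_0$ is close enough to $c\phi$ in $H^1\cap L^1$, then $n\ge1$, $|c_1-c|<\eps$, and $\|u(t)-c_1\phi(\cdot-x_1(t))\|_{H^1(\eps t,\infty)}\to0$.
\item[(b)] Let $b\le1$. There is a sequence of data $\phi*\mu_0$ converging to $c\phi$ in $L^1$ and in every $H^s$, $s<3/2$, each of whose solutions splits into two receding peakons of limiting heights $2c/3$ and $c/3$.
\end{itemize}
\end{corollary}

Decay on the right gives a more precise description. Put $p_*=\max(1,b-2)$.

\begin{theorem}\label{t:traj}
Let $b>1$ and $\mu_0((x,\infty))=O(x^{-p})$ for some $p>p_*$. Then $c_1>c_2>\cdots$, and each $x_j(t)-c_jt$ has a finite limit. Moreover, $n$ is the number of points in the support of $\mu_0$. In particular, $n=\infty$ unless $u$ is a finite multipeakon.
\end{theorem}

\begin{theorem}\label{t:sharp}
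For every $b>1$ other than $2$ and $3$, there is a datum with $\mu_0((x,\infty))=O(x^{-p_*})$ for which $n\ge1$ and $x_1(t)-c_1t$ has no finite limit.
\end{theorem}

Several of our tools appear in \cite{CQ}: the monotone one-sided moments of order $b-1$, a reference particle that is switched when the mass ahead of it doubles, and the bookkeeping of mass entering through a moving boundary. There they are applied to a solution that is close to one peakon. Our main step, Proposition~\ref{p:trap}, assumes nothing about the shape of the solution behind the reference particle, and it yields convergence. It relies on the coercivity of moments of other orders. The monotonicity of the mass to the right of a moving line follows \cite{MM,M1}.

\section{Extraction of the peakons}\label{s:extract}

We write $\kappa=b-1$ and $\theta(\xi)=1-e^{-|\xi|}$. The notation $X\lesssim Y$ means $X\le CY$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$.

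\subsection{Particles and moments}

The measure $\mu_t$ is the image of $\omega(t,\cdot)\mu_0$ under the flow $q(t,\cdot)$, where $q(0,\alpha)=\alpha$, $\omega(0,\alpha)=1$, and
\begin{equation}\label{lag}
q_t=u(t,q),\qquad \omega_t=\kappa\,\omega\int\operatorname{sgn}(q-y)e^{-|q-y|}\,d\mu_t(y).
\end{equation}
Indeed, write $|q(\alpha)-q(\alpha')|=\operatorname{sgn}(\alpha-\alpha')(q(\alpha)-q(\alpha'))$. Then Eq.~\eqref{lag} is a locally Lipschitz ODE for $q-\alpha\in W^{1,\infty}$ and a bounded Borel function $\omega$. It conserves mass and gives $|\log q_\alpha|\le Mt$ and $|\log\omega|\le|\kappa|Mt$, so its solution is global. Eq.~\eqref{flux} below is then the weak form of the equation. We call the trajectories $q(\cdot,\alpha)$ particles, whether or not they carry mass. Until Section~\ref{s:coll} we assume $\kappa>0$.

Let $\nu$ be a finite nonnegative measure, of mass $|\nu|$ and with field $U=\phi*\nu$. Note that $|U(y)-U(x)|\le|\nu|\theta(y-x)$. Given a point $x$, write $\xi=y-x$ and $\theta=\theta(\xi)$, and define
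\begin{gather*}
L=\int_{\xi\le0}e^{\xi}d\nu(y),\qquad R=\int_{\xi>0}e^{-\xi}d\nu(y),\qquad N=\nu((x,\infty)),\\
K_\lambda=\int_{\xi>0}\theta^\lambda d\nu,\quad Q_\lambda=\int_{\xi>0}\theta^\lambda e^{-\xi}d\nu,\quad
J_\lambda=\int_{\xi<0}\theta^\lambda d\nu,\quad P_\lambda=\int_{\xi<0}\theta^\lambda e^{\xi}d\nu .
\end{gather*}
Thus $U(x)=L+R$, and $4LR=U^2-U_x^2$ almost everywhere. Let $D$ denote the time derivative when $x$ and $\nu$ evolve by Eq.~\eqref{lag} in the field of $\nu$ alone. Symmetrizing the double integral gives $DN=\kappa LR$ and, for a fixed function $f$,
\begin{equation}\label{flux}
D\int f\,d\nu=\int f'U\,d\nu+\kappa\int f'LR\,dx .
\end{equation}
Applying this to $\mu_t$ with $f$ nondecreasing, we find, for all $z\in\R$ and all intervals $I$,
\begin{equation}\label{basic}
\mu_t((-\infty,z])\le\mu_0((-\infty,z]),\qquad \int_0^\infty\!\!\int_Iu\,d\mu_t\,dt\le M|I| .
\end{equation}
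If $0\le f'(s)\le e^{(y-s)/2}f'(y)$ for $s\le y$, then $\int f'R\,dx\le2\int f'd\nu$, and so
\begin{equation}\label{mono}
D\int f\,d\nu\le(1+2\kappa)\Big(\sup_{\operatorname{supp}f'}U\Big)\int f'\,d\nu .
\end{equation}

Next let $h$ be a function of $\xi>0$. Separating the field of the mass in $\xi\le0$ from that of the mass in $\xi>0$, we obtain
\begin{equation}\label{Dh}
D\int_{\xi>0}h\,d\nu=-L\int_{\xi>0}m_h\,d\nu+\frac12\iint k_h\,d\nu\,d\nu .
\end{equation}
The double integral runs over pairs of points to the right of $x$, whose distances from $x$ we call $\zeta\le\xi$, and
\begin{align*}
m_h&=\theta h'-\kappa e^{-\xi}h,\\
k_h&=h'(\xi)(e^{\zeta-\xi}-e^{-\zeta})+h'(\zeta)(e^{\zeta-\xi}-e^{-\xi})+\kappa e^{\zeta-\xi}(h(\xi)-h(\zeta)).
\end{align*}
For nondecreasing $h$ this implies
\begin{equation}\label{kh}
k_h\le(\theta h')(\xi)+(\theta h')(\zeta)+\kappa e^{\zeta-\xi}(h(\xi)-h(\zeta)).
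\end{equation}
The signs in part (a) of the next lemma are those of \cite[Proposition 1.3]{CQ}.

\begin{lemma}\label{l:mom}
The following hold with constants depending only on $\kappa$ and $\lambda$.
\begin{itemize}
\item[(a)] $\cD:=-DJ_\kappa\ge0$, and $0\le DK_\kappa\lesssim\iint\theta(\zeta)\theta(\xi)^{\kappa-1}e^{-\xi}\,d\nu\,d\nu$.
\item[(b)] $DJ_\lambda\le-C^{-1}U(x)P_\lambda$ for $0<\lambda<\kappa$.
\item[(c)] $DJ_{\kappa+1}\ge C^{-1}U(x)P_{\kappa+1}-C\cD$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $h=\theta^\lambda$ and put $r=\theta(\zeta)\le s=\theta(\xi)$. Then $m_h=(\lambda-\kappa)e^{-\xi}\theta^\lambda$ and
\[
k_h=e^{\zeta-\xi}\big\{\lambda rs^{\lambda-1}(2-r-r^\lambda s^{1-\lambda})+(\kappa-\lambda)(s^\lambda-r^\lambda)\big\}.
\]
Since $r^\lambda s^{1-\lambda}$ lies between $r$ and $r^\lambda$, we have $2-r-r^\lambda s^{1-\lambda}\asymp1-r=e^{-\zeta}$. Hence $DK_\lambda=X_\lambda+(\kappa-\lambda)Y_\lambda$, where
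\[
X_\lambda\asymp\iint rs^{\lambda-1}e^{-\xi},\qquad Y_\lambda=LQ_\lambda+\frac12\iint e^{\zeta-\xi}(s^\lambda-r^\lambda).
\]
Both are nonnegative, $X_{\kappa+1}\lesssim X_\kappa$, and
\[
X_\lambda+Y_\lambda\gtrsim LQ_\lambda+\iint s^\lambda e^{-\xi}\ge(L+R)Q_\lambda .
\]
The symmetry $(t,y)\mapsto(-t,-y)$ of Eq.~\eqref{lag} gives the same decomposition of $-DJ_\lambda$, with $P_\lambda$ in place of $Q_\lambda$. All three claims follow.
\end{proof}

\subsection{Screens}

A \emph{screen} is a $C^1$ curve $\Gamma$, defined for large $t$, such that
\[
\Gamma'\to v>0,\qquad\limsup_{t\to\infty}u(t,\Gamma)<v,\qquad L(\Gamma)\to0,\qquad\int^\infty L(\Gamma)\,dt<\infty ,
\]
where $L$ is computed from $\mu_t$. It will separate the peakons already found from the rest of the solution. We restrict $\Gamma$ to a half-line on which $u(t,\Gamma)<\Gamma'$, so that particles cross it only from right to left.

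From now on $\nu=\nu_t$ is the restriction of $\mu_t$ to $(-\infty,\Gamma(t)]$, and the quantities defined above refer to $\nu_t$. Let $\iota(dt)$ be the mass carried across $\Gamma$ during $dt$. Behind the screen,
\[
u=U+a,\qquad a(y)=a(\Gamma)e^{y-\Gamma},\qquad\int a\,d\nu\le ML(\Gamma),
\]
where $a$ is the field of the mass beyond $\Gamma$. This mass also contributes $-\kappa a$ to $\omega_t/\omega$. In particular,
\begin{equation}\label{mass}
d|\nu_t|=\iota-\kappa\Big(\int a\,d\nu\Big)dt .
\end{equation}
Hence $\iota$ is finite and $|\nu_t|$ converges. Set
\[
E=\iota+ML(\Gamma)\,dt,\qquad\delta(t)=E((t,\infty))\to0 .
\]
Differential inequalities are understood as inequalities between measures in $t$.

Let $x(t)\le\Gamma(t)$ be a particle, and let $f(\xi)$ be bounded, with $\theta|f'|\lesssim\min(1,e^\xi)$ for $\xi\ne0$. Since $|a(y)-a(x)|=\theta\max(a(x),a(y))$, we have
\begin{equation}\label{err}
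d\int f(\xi)\,d\nu=\Big(D\int f(\xi)\,d\nu\Big)dt+O(E).
\end{equation}

The line $\Gamma_0(t)=2v_0t$, with $v_0=(1+2\kappa)M$, is a screen. To see this, let $\psi(y)=\int_{-\infty}^ye^{-|s|/2}ds$ and $\Psi(t)=\int\psi(y-\Gamma_0(t))\,d\mu_t$. Eq.~\eqref{mono}, applied to $\mu_t$ along lines of speed $v_0$ and $2v_0$, gives
\[
\Psi(t)\le\int\psi(y-v_0t)\,d\mu_0,\qquad\Psi'\le-v_0L(\Gamma_0).
\]
Also $L(\Gamma_0)+\mu_t((\Gamma_0,\infty))\le\Psi$. Together with Eq.~\eqref{mass}, this proves the claim and the bound
\begin{equation}\label{first}
\mu_t((\Gamma_0,\infty))+\delta(t)\lesssim\mu_0((v_0t/2,\infty))+e^{-v_0t/4}.
\end{equation}

We call a screen \emph{active} if the ratio $(N(x)+\delta(t))/L(x)$ takes arbitrarily small values at points $(t,x)$ with $x\le\Gamma(t)$ and $L(x)>0$. Otherwise it is \emph{inactive}.

\begin{lemma}\label{l:inactive}
If $\Gamma$ is inactive, then $\nu_t((\eps t,\infty))\to0$ for every $\eps>0$. If in addition $\delta(t)=o(1/t)$, then $|\nu_t|\to0$.
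\end{lemma}

\begin{proof}
By assumption, $L(x)\lesssim N(x)+\delta(t)$ for $x\le\Gamma(t)$, and hence for all $x$. Fix $s$. We may assume $\delta(s)>0$, since otherwise $\nu_t=0$ for $t>s$. For $t\ge s$ put
\[
\rho(t)=\Gamma(s)+C_2\delta(s)(t-s),\qquad f(y)=\theta(y_+/2),\qquad Z(t)=\int f(y-\rho)\,d\nu_t .
\]
On $[\rho,\infty)$ we have $U\le3L(\rho+1)+N(\rho+1)\lesssim Z+\delta(s)$. By Eq.~\eqref{mono},
\[
dZ\le\big(C_1(Z+\delta(s))-C_2\delta(s)\big)\Big(\int f'(y-\rho)\,d\nu\Big)dt+C_1E,\qquad Z(s)=0,
\]
with $C_1$ independent of $s$ and $C_2$. Take $C_2=C_1(2C_1+1)$. The first term is then nonpositive while $Z\le2C_1\delta(s)$, so $Z\le C_1\delta(s)$ for all $t\ge s$. Therefore
\[
\nu_t((\rho(t)+1,\infty))\lesssim\delta(s)\qquad(t\ge s).
\]
Taking $s$ large proves the first claim.

Suppose that $|\nu_t|\to M'>0$. For large $s$, the last bound and Eq.~\eqref{basic} show that the interval $I=[-s,Cs]$ carries mass at least $M'/2$ whenever $s\le t\le s+s/\delta(s)$. Cutting $I$ into unit intervals and using the Cauchy--Schwarz inequality gives $\int_Iu\,d\mu_t\gtrsim1/s$ at these times. Eq.~\eqref{basic} then yields $1/\delta(s)\lesssim s$, which excludes $\delta(s)=o(1/s)$.
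\end{proof}

\subsection{An active screen is followed by a peakon}

\begin{proposition}\label{p:trap}
Let $\Gamma$ be active and let $\eta>0$ be small enough. There are $c,\sigma>0$ and a right-continuous curve $x(t)\le\Gamma(t)$, $t\ge t_0$, which follows particles except for jumps to the right of sizes $d_k$ at (finitely or infinitely many) times $t_1<t_2<\cdots$, and along which:
\begin{itemize}
\item[(a)] $t_k-t_{k-1}\ge1/(4\kappa M)$, $\ \sum d_k^\kappa<\infty$, $\ \nu_{t_k}([x(t_k),\infty))\ge\sigma$, and $N\le3\sigma\le3\eta L$;
\item[(b)] $K_\kappa\to0$, $\ P_{\kappa+1}\to0$, $\ \int^\infty P_{\kappa+1}\,dt<\infty$, and $\nu_t([x-\eps,x+\eps])\to c$ for every $\eps>0$.
\end{itemize}
\end{proposition}

\begin{proof}
Start at a point $(t_0,x(t_0))$ where $L=L_0>0$ and $N+\delta\le\eta^3L_0$, and put $\sigma=\eta^2L_0$. Follow the particle until $N\ge2\sigma$. Then jump to a point $x$ with $\nu((x,\infty))\le\sigma\le\nu([x,\infty))$, and repeat. A value ``before the jump'' is the value at time $t_k$ on the old particle.

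Between jumps $dN\le\kappa LN\,dt+\iota$, and the total influx is at most $\eta\sigma\le\sigma/2$. Hence $N\le3\sigma$ and
\begin{equation}\label{gap}
\int_{I_k}L\,dt\ge\frac1{4\kappa},\qquad I_k=(t_{k-1},t_k].
\end{equation}
In Steps 1 and 2 we assume that
\begin{equation}\label{boot}
\sigma\le\eta L\quad\text{on }[t_0,T).
\end{equation}
The constants in these two steps depend only on $\kappa$, and $\vartheta$ denotes such a constant in $(0,1)$. Put
\[
\gamma=\max(\kappa/2,\kappa-1),\qquad\ell=\kappa/\gamma\in(1,2],\qquad K=K_\kappa .
\]

\emph{Step 1: the mass ahead.} Let
\[
A=\frac1\sigma\int_{\xi>0}h\,d\nu\le3,\qquad h=\theta^\gamma e^{-\xi/2}.
\]
By H\"older's inequality, $A^\ell\lesssim K/\sigma$. We have $-m_h=((\kappa-\gamma)e^{-\xi}+\theta/2)h\gtrsim h$. Since $\theta|h'|\lesssim h$, the field of the mass in $\xi>0$ contributes $O(NA)$ to $DA$. So $DA\gtrsim LA$ for small $\eta$.

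Next, $\kappa-\gamma\le\min(1,\gamma)$. The kernel in Lemma~\ref{l:mom}(a) is therefore at most $\theta(\zeta)^{\kappa-\gamma}e^{-\zeta/2}h(\xi)$, and H\"older's inequality gives $DK\lesssim\sigma^2A^\ell$. By Eqs.~\eqref{err} and \eqref{boot}, between jumps,
\begin{equation}\label{AK}
d(A^\ell)\ge C^{-1}LA^\ell dt-CE/\sigma,\qquad dK\le C\eta\sigma LA^\ell dt+CE .
\end{equation}

Let $\Delta_k\ge0$ be the drop of $K$ at the $k$th jump. Let $A_k$ and $A_k^+$ be the values of $A$ before and after it. With $\tilde\theta=\theta((\xi-d_k)_+)$ we have $\theta^\gamma\le\tilde\theta^\gamma+(\theta^\kappa-\tilde\theta^\kappa)^{1/\ell}$, and so
\[
A_k\le A_k^++C(\Delta_k/\sigma)^{1/\ell}.
\]
By Eqs.~\eqref{gap} and \eqref{AK}, $(A_k^+)^\ell\le\vartheta A_{k+1}^\ell+CE(I_{k+1})/\sigma$. Increasing $\vartheta<1$, we get
\[
A_k^\ell\le\vartheta A_{k+1}^\ell+C(\Delta_k+E(I_{k+1}))/\sigma .
\]
For the last jump up to time $T$ we have instead $A_k^\ell\lesssim A(T)^\ell+(\Delta_k+\delta(t_k))/\sigma$.

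Fix $s\in[t_0,T)$ and sum over $s<t_k\le T$. Using the first inequality of Eq.~\eqref{AK} once more, we find
\[
\sum A_k^\ell+\int_s^TLA^\ell dt\lesssim\frac1\sigma\Big(K(T)+\sum\Delta_k+\delta(s)\Big).
\]
The second inequality gives $K(T)+\sum\Delta_k\le K(s)+C\delta(s)+C\eta\sigma\int_s^TLA^\ell dt$. For small $\eta$ the last term can be absorbed, and
\begin{equation}\label{ahead}
K(T)+\sum\Delta_k+\sigma\sum A_k^\ell\lesssim K(s)+\delta(s).
\end{equation}
For $s=t_0$ the right-hand side is at most $\eta\sigma$. Before the $k$th jump, mass at least $\sigma$ lies in $\xi\ge d_k$, and $K\lesssim\eta\sigma$. Thus $d_k\le1$, and mass at least $\sigma/2$ lies in $d_k\le\xi\le1$. It follows that $d_k^\gamma\lesssim A_k$, so
\begin{equation}\label{jumps}
\sum_{t_k\le T}d_k^\kappa\lesssim\eta .
\end{equation}

\emph{Step 2: the mass behind.} Define
\[
G=|\nu|-J_\kappa\asymp L+N,\qquad B=\frac{J_\gamma-J_\kappa}G\asymp\frac{P_\gamma}G,\qquad g=\frac{\cD}G\ge0 .
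\]
Then $0\le B\le1$. By Lemma~\ref{l:mom} and Eq.~\eqref{err}, between jumps,
\begin{equation}\label{GB}
d\log G\ge g\,dt-CE/G,\qquad dB\le(-C^{-1}LB+g)\,dt+CE/G .
\end{equation}
Atoms of $\iota$ cause no difficulty, since they raise $G$ and lower $B$. Also $\int E/G\lesssim1$.

Consider a jump of size $d$, and mark the values after it by $+$. For $\xi\le0$ the jump replaces $\theta$ by $\theta+e^\xi\theta(d)$. This raises $\theta^\kappa$ by at most $Ce^\xi(d^\kappa+d\,\theta^{\kappa-1})$, where the second term is omitted if $\kappa\le1$. The mass in $0<\xi<d$ adds at most $Nd^\kappa$ to $J_\kappa$. By H\"older's inequality, with the same convention,
\[
0\le1-G^+/G\lesssim d^\kappa+d\,B^{(\kappa-1)/\gamma}.
\]
By Eq.~\eqref{jumps}, $G^+/G$ is as close to $1$ as we wish when $\eta$ is small. For every $\eps>0$ we obtain
\begin{equation}\label{GBjump}
\log\frac G{G^+}\le\eps B^\ell+C_\eps d^\kappa,\qquad B^+\le(1+\eps)\frac G{G^+}B+C_\eps d^\gamma .
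\end{equation}
The first bound is Young's inequality. For the second, write $\theta^\gamma-\theta^\kappa=\theta^\gamma(1-\theta^{\kappa-\gamma})$. The last factor is decreasing in $\theta$ and is $O(e^{-|\xi|})$, while $(\theta+d)^\gamma\le(1+\eps)\theta^\gamma+C_\eps d^\gamma$.

Let $B_k$ be the value before the $k$th jump. Eqs.~\eqref{gap}, \eqref{GB} and \eqref{GBjump}, with $B\le1$, give
\[
B_{k+1}\le\vartheta B_k+Cd_k^\gamma+C\min\Big(1,\int_{I_{k+1}}(g\,dt+E/G)\Big).
\]
By Minkowski's inequality and Eq.~\eqref{jumps}, $\sum B_k^\ell\lesssim1+\int_{t_0}^Tg\,dt$. Adding up the changes of $\log G$, with $\eps$ small in Eq.~\eqref{GBjump}, we conclude that
\begin{equation}\label{logG}
\log\frac{G(T)}{G(t_0)}\ge\frac12\int_{t_0}^Tg\,dt-C .
\end{equation}
Hence $L(x(T))\ge L_0/C-3\sigma\ge2\sigma/\eta$ for small $\eta$. By right-continuity, Eq.~\eqref{boot} extends beyond $T$. It therefore holds for all time, and (a) is proved.

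\emph{Step 3: convergence.} Since $G\le M$, Eq.~\eqref{logG} gives $\int^\infty g\,dt<\infty$, and then $\sum B_k^\ell<\infty$. So the total decrease of $\log G$ is finite, and $G$ tends to some $c>0$. Eqs.~\eqref{GB} and \eqref{GBjump} give $B\to0$, and hence $P_{\kappa+1}\le P_\gamma\to0$. The quantity $J_{\kappa+1}$ is bounded and increases at jumps. Lemma~\ref{l:mom}(c) and Eq.~\eqref{err} thus give $\int^\infty P_{\kappa+1}dt<\infty$.

To treat $K$, take $h=\xi\theta^\kappa$. Then $m_h=\theta^{\kappa+1}$ and $h'\lesssim\theta^\kappa$, so $k_h\lesssim\theta(\xi)^{\kappa+1}$ by Eq.~\eqref{kh}. Since $\Gamma-x=O(t)$ and $N\le3\eta L$, for large $t$ we have
\[
d\int_{\xi>0}h\,d\nu\le-\tfrac12LK_{\kappa+1}\,dt+CtE ,
\]
and the integral decreases at jumps. Therefore $\int^TK_{\kappa+1}dt=o(T)$, and $\liminf K=0$ by H\"older's inequality. Eq.~\eqref{ahead} improves this to $K\to0$. The last claim of (b) follows from $K\to0$, $P_\gamma\to0$ and $G\to c$.
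\end{proof}

Since $e^{x-\Gamma}L(x)\le L(\Gamma)$ and $L(x)$ is bounded below, we also have
\begin{equation}\label{far}
a(x)\lesssim e^{x-\Gamma}\lesssim L(\Gamma)\to0 .
\end{equation}
Hence $u(t,x(t)+\cdot)\to c\phi$ locally uniformly. Let $\bar x$ be a mollification of $x$ in time. The jumps are separated in time and tend to zero, so $\bar x-x\to0$ and $\bar x'\to c$. The curve
\[
\Gamma^+=\bar x-1
\]
is again a screen, because $u(t,\Gamma^+)\to c/e$ and $L(\Gamma^+)\lesssim P_{\kappa+1}$.

\subsection{Proof of the resolution theorem}

\begin{proof}[Proof of Theorem~\ref{t:res}]
Start from $\Gamma_0$. As long as $\Gamma_{j-1}$ is active, Proposition~\ref{p:trap} produces $c_j=c$, $x_j=\bar x$ and $\Gamma_j=\Gamma_{j-1}^+$. We extend $x_j$ arbitrarily to $[0,\infty)$. Let $n$ be the index of the first inactive screen, with $n=\infty$ if there is none. By Eq.~\eqref{far}, $x_j-x_{j+1}\to\infty$, and so $c_j\ge c_{j+1}$.

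Let $\nu^j_t$ be the part of $\mu_t$ behind $\Gamma_j$. The mass between $\Gamma_j$ and $\Gamma_{j-1}$ tends to $c_j$ and concentrates at $x_j$. Hence, for each finite $j\le n$,
\begin{equation}\label{dec}
|\nu_t^j|\to M-\sum_{i\le j}c_i,\qquad\|w(t)-\phi*\nu^j_t\|_{H^1}\le\sqrt2\sum_{i>j}c_i+o(1).
\end{equation}
Fix $\eps>0$. Take $j=n$ if $n<\infty$, and otherwise take any $j$ so large that $c_j<\eps/2$. In both cases $\nu^j_t((\eps t/2,\infty))\to0$, in the first by Lemma~\ref{l:inactive}. This gives Eq.~\eqref{res1}.

Moreover, $\|\phi*\nu^j\|_{H^1}^2\le2\int u\,d\nu^j$. Eq.~\eqref{basic} with $I=[-\eps T,\eps T]$ yields
\[
\limsup_{T\to\infty}\frac1T\int^T\|\phi*\nu^j_t\|_{H^1}^2dt\le4M\eps ,
\]
and Eq.~\eqref{res2} follows.

If $\mu_0((x,\infty))=o(1/x)$, then $\Gamma_0$ is active, by Eq.~\eqref{first} and Lemma~\ref{l:inactive}. If $M':=M-\sum c_j$ vanishes, then $w\to0$ in $H^1(\R)$ by Eq.~\eqref{dec}.

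Finally let $b=2$ or $3$. The quantities
\[
\sigma_k(\mu)=\int_{y_1<\dots<y_k}\prod_{i<k}\theta(y_{i+1}-y_i)^\kappa\,d\mu^{\otimes k}
\]
are conserved for multipeakons (see \cite{LS} and \cite[Section 1]{CQ}). By continuity of the flow they are conserved for all our solutions. By Eqs.~\eqref{res2} and \eqref{dec}, along a sequence of times there are measures $\nu\le\mu_t$ with $|\nu|\to M'$ and $\iint e^{-|y-z|}d\nu\,d\nu\to0$. Hence $k!\,\sigma_k(\mu_0)\ge(M')^k$ for all $k$.

On the other hand, choose $z$ with $\mu_0(\{|y|>z\})\le\eps M$. Distinguish whether or not half of the $k$ points lie in $[-z,z]$, and use the arithmetic-geometric mean inequality on their gaps. For large $k$ this gives
\[
k!\,\sigma_k(\mu_0)\le M^k\big[(Cz/k)^{\kappa(k/2-1)}+2^k\eps^{k/2}\big].
\]
So $M'\le2M\sqrt\eps$ for every $\eps>0$, and $M'=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:stab}(a)]
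By \cite[Theorem 1.4]{CQ}, if $b>1$ and $u_0=\phi*\mu_0$ is close enough to $c\phi$ in $H^1\cap L^1$, then for all $t\ge0$ the function $u(t)$ is as close as we wish in that norm to a translate of $c\phi$. We may thus assume $\eps<c$, $\sup u(t)\ge c-\eps/3$ for all $t$, and $M\le c+\eps/3$. Eq.~\eqref{res2} forces $n\ge1$ and $c_1\ge c-\eps/3$. Hence $\sum_{j\ge2}c_j<\eps$, and Eq.~\eqref{res1} gives the claim.
\end{proof}

\section{Speeds and trajectories}\label{s:traj}

We now show that decay of the influx passes from one screen to the next. Constants may depend on the solution, and $t$ is large.

\begin{lemma}\label{l:rate}
Let $\Gamma$ be a screen with $\int^\infty t^p\iota(dt)<\infty$, and let $p_*<p'<p$.
\begin{itemize}
\item[(a)] If $\Gamma$ is inactive, then $|\nu_t|=O(t^{-p})$.
\item[(b)] If $\Gamma$ is active and $\eta$ is small enough, then the influx $\iota^+$ through $\Gamma^+$ satisfies $\int^\infty t^{p'}\iota^+(dt)<\infty$. Moreover, $x(t)-\int^t\mu_s((\Gamma^+,\Gamma])\,ds$ converges, and
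\begin{equation}\label{S}
\mu_t((\Gamma,\infty))=\mathrm{const}-\int_t^\infty f(s)\,ds+O(t^{-p})\quad\text{with}\quad0\le f\lesssim e^{x-\Gamma}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{l:inactive}, $U\to0$ uniformly on $[vt/2,\Gamma]$. Since $\limsup a(\Gamma)<v$,
\[
dL(\Gamma)\le\Big(\int e^{y-\Gamma}\big((1+\kappa)U+a-\Gamma'\big)d\nu\Big)dt+\iota\le\big(-C^{-1}L(\Gamma)+Ce^{-vt/3}\big)dt+\iota .
\]
Hence $\int^\infty t^pL(\Gamma)dt<\infty$ and $\delta(t)=O(t^{-p})$. Lemma~\ref{l:inactive} gives $|\nu_t|\to0$, and Eq.~\eqref{mass} gives the rate.

(b) Put $\beta=\kappa+\eps$ and $\lambda=\kappa-\eps$. Here $\eps\in(0,\kappa/2]$ is so small that $p'>\beta-1$ and $p\lambda-p'\beta>\beta-\lambda$.

\emph{The mass ahead.} Let $H=\int_{\xi>0}h\,d\nu$, where $h=\theta^\beta(\xi+ct/4)^p$, and put $z=p/(\xi+ct/4)\le\eps$. Then
\[
\theta h'=(\beta e^{-\xi}+z\theta)h,\qquad m_h=(\eps e^{-\xi}+z\theta)h\ge\max(\eps e^{-\xi},z)\,h .
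\]
Also $h(\xi)-h(\zeta)\lesssim(e^{-\zeta}+z(\xi)(\xi-\zeta))h(\xi)$. By Eq.~\eqref{kh}, $k_h\le C(m_h(\xi)+m_h(\zeta))$, with $C$ depending only on $\kappa$, $p$ and $\eps$. The explicit time derivative of $h$ is at most $cm_h/4$.

The field $a$ contributes $\int a\,(\theta h'-\kappa h)\,d\nu$ to $H'$. This integrand is at most $Ca(x)m_h$ for $\xi\le2$, and at most $-\kappa ah/4$ for $\xi>2$. Now $a(x)\to0$ and $N\le3\eta L$, and $L\ge c/2$ for large $t$. So for small $\eta$,
\[
dH\le-\Big(\frac c8\int_{\xi>0}m_h\,d\nu+\frac\kappa4\int_{\xi>2}ah\,d\nu\Big)dt+Ct^p\iota .
\]
Since $H$ decreases at jumps, we conclude that
\begin{equation}\label{rate1}
K_\beta=O(t^{-p}),\qquad\int^\infty t^p\Big(Q_\beta+\int_{\xi>2}a\,d\nu\Big)dt<\infty .
\end{equation}
With Eq.~\eqref{mass}, this proves Eq.~\eqref{S} for $f=\kappa\int_{\xi\le2}a\,d\nu$.

\emph{The jumps.} Between jumps, $dQ_\beta\le CQ_\beta\,dt+\iota$, because $\omega\theta^\beta e^{-\xi}$ has bounded logarithmic derivative along each particle. As in the proof of Eq.~\eqref{jumps}, $d_k^\beta\lesssim Q_\beta$ before the $k$th jump. With $\tau=1/(4\kappa M)$, it follows that
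\[
d_k^\beta\lesssim\int_{t_k-\tau}^{t_k}Q_\beta\,dt+\iota((t_k-\tau,t_k]).
\]
So $\sum t_k^pd_k^\beta<\infty$. Since $t_k\gtrsim k$, H\"older's inequality and the choice of $\eps$ give
\begin{equation}\label{rate2}
\sum t_k^{p'}d_k^\lambda<\infty,\qquad\sum d_k<\infty .
\end{equation}

\emph{The mass behind.} Let $\hat J=\int_{-3<\xi<0}\theta^\lambda d\mu_t$. Apply Lemma~\ref{l:mom}(b) to the restriction of $\mu_t$ to $(x-3,\infty)$, whose field at $x$ tends to $c$. The remaining mass changes the logarithmic derivative of $\omega\theta^\lambda$ by $O(L(x-3))=o(1)$. Particles can only leave the window at $x-3$, since $u(x-3)\to ce^{-3}$. Hence $d\hat J\le-C^{-1}\hat J\,dt$ between jumps.

At a jump, $\hat J^+\le(1+\eps')\hat J+C_{\eps'}d_k^\lambda$ for any $\eps'>0$. The jumps are separated in time, so
\[
\hat J(t)\lesssim e^{-t/C}+\sum_{t_k\le t}e^{-(t-t_k)/C}d_k^\lambda,\qquad\text{and}\qquad\int^\infty t^{p'}\hat J\,dt<\infty .
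\]
Consider a particle that crosses $\Gamma^+$ during a late time interval $I$ of length $1/(8M)$. It stays in $-2<\xi<-1/2$ throughout $I$, and its weight varies by a bounded factor. Thus $\iota^+(I)\lesssim\int_I\hat J\,dt$, which proves the claim on $\iota^+$.

\emph{The speed.} By Eq.~\eqref{far} and H\"older's inequality,
\begin{align*}
|u(x)-\mu_t((\Gamma^+,\Gamma])|&\le\int_{(\Gamma^+,\Gamma]}\theta\,d\mu_t+L(\Gamma^+)+a(x)\\
&\lesssim\hat J^{\min(1,1/\lambda)}+Q_\beta^{\min(1,1/\beta)}+K_\beta+L(\Gamma^+)+L(\Gamma).
\end{align*}
Every term is integrable in time. For the first two this follows from H\"older's inequality and $p'>\beta-1$. Since $x'=u(x)$ between jumps and $\sum d_k<\infty$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:traj}]
By Eq.~\eqref{first}, Lemma~\ref{l:rate} applies successively to all the screens, with a decreasing sequence of exponents above $p_*$. Put $S_j(t)=\mu_t((\Gamma_j,\infty))$ and $\bar S_j=c_1+\dots+c_j$. Then $S_j=\bar S_j-F_j$ up to an integrable error, where
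\[
0\le F_j(t)\lesssim\int_t^\infty e^{x_{j+1}-\Gamma_j}ds\quad(j<n),\qquad F_n=0\quad\text{if }n<\infty .
\]
The lemma also gives
\begin{equation}\label{xj}
x_j(t)=c_jt+\int^t(F_{j-1}-F_j)\,ds+\mathrm{const}+o(1).
\end{equation}
The function $F_0$ decays exponentially, and so does $F_j$ whenever $c_j>c_{j+1}$.

Suppose that $c_i=\dots=c_k$ is a maximal block of equal speeds, with $i<k$. Such a block is finite because $\sum c_j\le M$. Then
\[
x_i-x_k=\int^t(F_{i-1}-F_i-F_{k-1}+F_k)\,ds+O(1)
\]
is bounded above, a contradiction. So the speeds are distinct and every $F_j$ decays exponentially. By Eq.~\eqref{xj}, $x_j-c_jt$ converges. We also see that $S_j-\bar S_j$ is integrable.

Clearly $n$ does not exceed the number of points in the support. Suppose that $n<\infty$ and that the support has more than $n$ points. Lemma~\ref{l:rate}(a) gives $\bar S_n=M$. Choose particles $q_1>\dots>q_n$ that cut the line into $n+1$ open intervals of positive mass, and set $q_{n+1}=-\infty$.

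Each $N_i(t)=\mu_t((q_i,\infty))$ is positive and nondecreasing, with $N_i'=\kappa LR$, where $L$ and $R$ are now computed from $\mu_t$ at $q_i$. Its limit is one of $\bar S_1,\dots,\bar S_n$. Otherwise $q_i$ would divide the mass of some peakon, and $LR$ would have a positive limit. Hence two consecutive functions $N_i$ and $N_{i+1}$ have the same limit $\bar S_j$.

The mass $m(t)$ of $(q_{i+1},q_i)$ is at most $\bar S_j-N_i(t)$, so it tends to $0$. It is also integrable. Indeed, if $q_i\le\Gamma_j$, then $N_i\ge S_j$. If not, then for large $t$ we have $\Gamma_j<q_i\le x_j+1$ and $R\gtrsim1$, so that $S_j-N_i\lesssim L\lesssim N_i'$. Now consider
\[
W=\int_{q_{i+1}<y<q_i}\Big[\frac{\theta(y-q_{i+1})\,\theta(q_i-y)}{\theta(q_i-q_{i+1})}\Big]^\kappa d\mu_t(y)\le m(t).
\]
The mass to the right of the interval creates a field $re^y$ in it. This field changes $\log\theta(z-y)$, for $y<z$, at the rate $re^y$, and it changes $\log\omega$ at the rate $-\kappa re^y$. Its contributions to $W'$ therefore cancel. The same holds for the mass to the left. Hence $|W'|\lesssim mW$, and $W$ stays bounded away from zero. This contradicts $m\to0$.
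\end{proof}

\section{Collisions and sharpness}\label{s:coll}

For two particles with masses $m_1,m_2$ at $q_1<q_2$, put $d=q_2-q_1$. Eq.~\eqref{lag} gives the known relations \cite{DHH2,HS2}
\begin{equation}\label{two}
m_1+m_2=\mathrm{const},\qquad m_1m_2\theta(d)^\kappa=\mathrm{const},\qquad d'=(m_2-m_1)\theta(d).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c:stab}(b)]
Here $\kappa\le0$. For any $d(0)>0$ we can choose $m_2>m_1>0$ with $m_1+m_2=c$ and $m_1m_2=\frac29c^2\theta(d)^{|\kappa|}$. These identities persist, so $m_2-m_1\ge c/3$ for all time. Hence $d\to\infty$ and $(m_1,m_2)\to(c/3,2c/3)$. Take $q_1(0)=0$ and let $d(0)\to0$. The data converge to $c\phi$, because translation of $\phi$ is continuous in the stated norms.
\end{proof}

We return to $\kappa>0$ and compute the effect of small peakons on a large one. Let $\eps\to0$, and let $\Lambda=(\log(1/\eps))^r$ for some fixed $r>1$.

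\begin{lemma}\label{l:two}
Let $\kappa>2$. A peakon of mass $c$ that overtakes one of mass $\eps$ is shifted by $(C_\kappa+o(1))(4\eps/c)^{1/\kappa}$, where $C_\kappa>0$. The gap is smaller than $\Lambda$ for a time $O(\Lambda)$.
\end{lemma}

\begin{proof}
The constants in Eq.~\eqref{two} are $c+\eps$ and $c\eps$. Let the gap be smallest at $t=0$, where $\theta=\theta_0=(4c\eps/(c+\eps)^2)^{1/\kappa}$. For $t>0$,
\[
m_2-m_1=(c+\eps)\sqrt{1-(\theta_0/\theta)^\kappa},\qquad dt=\frac{d\theta}{\theta(1-\theta)(m_2-m_1)} ,
\]
which gives the duration. Since $q_2'=c+\eps-m_1\theta$ and the motion is symmetric about $t=0$, the shift equals
\[
d(0)+2\int_0^\infty(\eps-m_1\theta)\,dt .
\]
Where $\theta\ge1/2$ we have $|\eps-m_1\theta|\lesssim\eps(1-\theta)$, so this region contributes $O(\eps)$. Where $\theta\le1/2$, the term $\eps$ contributes $O(\eps\log(1/\eps))=o(\theta_0)$. Substituting $\theta=\theta_0y$ in what is left, we see that the shift divided by $\theta_0$ tends to
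\[
C_\kappa=1-\int_1^\infty\big((1-y^{-\kappa})^{-1/2}-1\big)dy .
\]
This is strictly increasing in $\kappa$, and $C_2=0$.
\end{proof}

\begin{lemma}\label{l:three}
Let $0<\kappa<2$, $\kappa\ne1$. There are $k_1>0$ and a nonempty open set of triples $(r_1,r_2,d)\in(0,\infty)^3$ with the following property. Let a particle of mass $c\in[1/2,2]$ start at distance $\Lambda$ behind a pair with masses $\eps r_1,\eps r_2$ and gap $d$. For small $\eps$, after a time $O(\Lambda)$ the rightmost particle is at distance $\Lambda$ from the others, and its mass $\tilde c$ satisfies $k_1\eps\le|\tilde c-c|\lesssim\eps$.
\end{lemma}

\begin{proof}
Rescale the total mass to $1$. Label the particles $0,1,2$ from the left, with gaps $d_0,d_1$. We write $\approx$ for equality up to a factor $1+o(1)$, locally uniformly in $(r_1,r_2,d)$. The collision has three stages, each lasting $O(\Lambda)$.

The first stage ends when $m_1+m_2=\sqrt\eps$. Up to errors $O(\sqrt\eps)$ in logarithmic derivatives, Eq.~\eqref{lag} shows that $m_j\theta(q_j-q_0)^\kappa$ is constant for $j=1,2$, and that $e^{d_0}-1$ and $e^{d_0}(e^{d_1}-1)$ decay like $e^{-t}$. At the end of this stage,
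\[
g:=\frac{d_1}{d_0}\approx e^d-1,\qquad\rho:=\frac{m_2}{\sqrt\eps}\approx\frac{r_2}{r_1e^{\kappa d}+r_2},\qquad Z:=\sqrt\eps\,d_0^\kappa\asymp\eps ,
\]
and the initial mass of the pair is $\approx Z[1-\rho+\rho(1+g)^\kappa]$.

The second stage ends when $m_0+m_1=\sqrt\eps$. Put $N_0=m_1+m_2$ and $N_1=m_2$. Up to errors $O(d_0+d_1)$,
\[
\Big(\log\frac{N_i}{1-N_i}\Big)'=\kappa,\qquad(\log d_i)'=2N_i-1,\qquad\big(\log[d_i^\kappa N_i(1-N_i)]\big)'=0 .
\]
By continuity, the gaps remain $O(\eps^{1/(2\kappa)})$ and the integrated errors are $o(1)$. At the end of this stage,
\[
m_0\approx\rho\sqrt\eps,\qquad m_1\approx(1-\rho)\sqrt\eps,\qquad\sqrt\eps\,d_0^\kappa\approx Z/\rho,\qquad\sqrt\eps\,d_1^\kappa\approx Z\rho g^\kappa .
\]

The third stage is the mirror image of the first. The mass left behind is therefore
\[
\approx m_0(d_0+d_1)^\kappa+m_1d_1^\kappa\approx Z\big[(1+g\rho^{2/\kappa})^\kappa+\rho(1-\rho)g^\kappa\big].
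\]
The final and initial brackets differ by $\kappa g(\rho^{2/\kappa}-\rho)+\rho(1-\rho)g^\kappa+O(g^2)$. Since $\kappa\ne1,2$, this is nonzero for $\rho=1/2$ and small $g>0$, and hence also nearby.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
We first describe one step of the construction. Let $\mu_0$ be a finite sum of point masses with $M\le9/8$ and $c:=c_1\ge7/8$, and let $\eta>0$. We claim that there are a finite sum $\pi$ of point masses in $[1/\eta,\infty)$ and equally spaced times $1/\eta<s_1<s_2<s_3$ such that:
\begin{itemize}
\item $|\pi|<\eta$, and $\pi([x,\infty))\le Cx^{-p_*}$ for all $x>0$;
\item at time $s_i$, the solution with datum $\mu_0+\pi$ has a particle of mass greater than $c-\eta$ at a point $y_i\ge s_i/2$, and $y_3$ is the rightmost particle;
\item $|y_1-2y_2+y_3|\ge k_0$.
\end{itemize}
Here $C$ and $k_0>0$ depend only on $b$.

Call a quantity negligible if it is $O(\eps^k)$ for every $k$. Over times polynomial in $1/\eps$, a particle at distance at least $\Lambda$ from all others moves freely up to negligible errors. Over times $O(\Lambda)$, Gronwall's inequality shows that a group of particles is negligibly affected by those at distance $\gg\Lambda$.

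By Theorem~\ref{t:traj}, after a time $O(\Lambda)$ the leading particle of $\mu_0$ has mass $c+o(1)$ and is at distance $\Lambda$ from the rest. We call whichever particle carries this mass the leader. Between collisions, everything behind the leader has total mass at most $1/4+o(1)$. It therefore moves at speed at most $1/3$ and keeps falling behind. So the collisions arranged below are isolated, up to negligible errors.

If $\kappa>2$, let $\pi$ have masses $(i\log i)^{-\kappa}$ at the points $i(\log i)^{\kappa/(\kappa-1)}$, for $1/\eps\le i\le1/\eps^2$. Then $\pi([x,\infty))\lesssim x^{1-\kappa}=x^{-p_*}$. Take $1<r<\kappa/(\kappa-1)$ in the definition of $\Lambda$, so that the spacings are $\gg\Lambda$. Each of these particles moves by $o(1)$ before the leader reaches it. By Eq.~\eqref{two}, each collision restores the leader's mass. By Lemma~\ref{l:two}, the total shift tends to
\[
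C_\kappa(4/c)^{1/\kappa}\lim_{\eps\to0}\sum_{1/\eps\le i\le1/\eps^2}\frac1{i\log i}=C_\kappa(4/c)^{1/\kappa}\log2 .
\]
All the collisions occur between $s_1=\eps^{-1}$ and $s_2=\eps^{-3}$, and the claim follows.

If $\kappa<2$, let $\pi$ be a pair as in Lemma~\ref{l:three}, placed at $Y=\vartheta/\eps$. Then $\pi([x,\infty))\lesssim1/x$. Before the leader arrives, the parameters $(r_1,r_2,d)$ change by $O(\vartheta)$. For a small $\vartheta$ depending only on $b$, they stay in the open set of the lemma. The collision then changes the leader's speed by at least $k_1\eps$. Take $s_2=Y/c-\sqrt Y$. The values of $y_1-2y_2+y_3$ for the time spacings $Y/2$ and $Y/4$ differ by at least $k_1\vartheta/4-o(1)$, so one of the two spacings proves the claim.

Now start from a unit mass at the origin and apply the claim repeatedly, with $\eta=\eta_k\le2^{-k-3}$ at step $k\ge1$. The mass of the rightmost particle is nondecreasing, and by Theorem~\ref{t:traj} it tends to $c_1$. Hence the bounds $c_1\ge7/8$ and $M\le9/8$ persist. If the $\eta_k$ decrease fast enough, the limiting datum has tail $O(x^{-p_*})$. By continuity of the flow we can also ensure that, at the three times of step $k$, its solution has mass at least $3/4$ within $1/k$ of $y_i$.

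Since $y_i\ge s_i/2$ and $M\le9/8$, Eq.~\eqref{res1} shows that $n\ge1$ and that $x_1(s_i)-y_i\to0$ as $k\to\infty$. So $x_1(s_1)-2x_1(s_2)+x_1(s_3)$ does not tend to zero, and $x_1(t)-c_1t$ has no finite limit.
\end{proof}

\section{Conclusions and Future Directions}\label{s:concl}

For nonnegative momentum, we have proved the break-up into peakons observed by Holm and Staley, for every $b>1$, in the sense of Eqs.~\eqref{res1} and \eqref{res2}. The value $b=1$ is the exact boundary between asymptotic stability and nonlinear instability. The lack of integrability is visible in the trajectories, whose convergence to straight lines requires the decay exponent to exceed $\max(1,b-2)$.

Some questions are left open. For $b\ne2,3$ we have not decided whether $\sum c_j=M$ always holds. Any missing mass moves sublinearly and has vanishing $H^1$ norm on time average, but we have not excluded that it refocuses on a set of times of density zero. This is why convergence on the whole line is stated as an average. We also do not know whether $n=0$ can occur for very slowly decaying data. Finally, our arguments use the sign of the momentum throughout, and they do not describe the ramp-cliff and lefton regimes.

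\end{document}
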